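\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}[theorem]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\BA}{\mathrm{BA}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\ock}{\omega_1^{CK}}

\title{Faithful Borel Completeness of Countable Boolean Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the countable Boolean algebras are faithfully Borel complete: the isomorphism types of structures in any countable language correspond, by Borel maps in both directions, to the isomorphism types in a Borel class of Boolean algebras.
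Vaught's conjecture for infinitary theories of Boolean algebras is therefore equivalent to the full infinitary conjecture.
The reduction assembles a Stone space from compact modules converging to one point, and the modules are told apart by counting points with prescribed Cantor--Bendixson behavior.
It also yields a computable Boolean algebra of Scott rank $\ock$ and unbounded gaps in the Scott spectra of Boolean algebras.
Linear orderings, by contrast, are Borel complete but not faithfully so.
\end{abstract}

\maketitle

\section{Introduction}

Borel reducibility compares classification problems by asking whether the objects of one class can be converted into objects of another in a way that preserves and reflects isomorphism.
Friedman and Stanley \cite{FS89} introduced this comparison for countable structures and showed that graphs, trees and linear orderings all have the greatest possible complexity.
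A reduction need not, however, turn an axiomatizable class into an axiomatizable class.
Reductions that do are called faithful, and they transfer statements about the models of a theory, such as Vaught's conjecture.
In this article, we construct a faithful reduction from arbitrary countable structures to Boolean algebras.

Countable Boolean algebras, or dually the compact metrizable zero-dimensional spaces, have a long history as a test case for classification.
Ketonen \cite{Ket78} gave complete invariants for them and proved that every countable commutative semigroup embeds in their semigroup of isomorphism types.
Iverson \cite{Ive91} proved Vaught's conjecture for their first-order theories.
Camerlo and Gao \cite{CG01} proved that they are Borel complete, and that the same holds for the models of each complete first-order theory of Boolean algebras with more than one countable model.

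For theories in the infinitary logic $L_{\omega_1\omega}$, the known Borel complete classes behave in two ways.
Graphs are faithfully Borel complete, and so are torsion-free abelian groups by work of Paolini and Shelah \cite{PS}.
On the other side, Steel \cite{Ste78} proved the infinitary Vaught conjecture for trees, and so for linear orderings.
Gao \cite{Gao01} showed that linear orderings are not faithfully Borel complete, and Gonzalez and Harrison-Trainor \cite{GHT} showed that every satisfiable $\Pi_\alpha$ sentence of linear orderings has a model with a $\Pi_{\alpha+4}$ Scott sentence.
The results above leave open which way Boolean algebras behave, and to our knowledge the question has remained open since.

We recall the notions involved.
Write $\Mod(L)$ for the Polish space of $L$-structures with universe $\omega$, and $\BA$ for the space of Boolean algebras with universe $\omega$.
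A set of structures is \textbf{invariant} if it is closed under isomorphism.

\begin{definition}
A \textbf{Borel reduction} from $\Mod(L)$ to an invariant Borel class $\mathcal{C}$ is a Borel map $\Phi:\Mod(L)\to\mathcal{C}$ such that $G\cong H$ if and only if $\Phi(G)\cong\Phi(H)$.
It is \textbf{faithful} if, for every invariant Borel $\mathcal{A}\subseteq\Mod(L)$, the closure of $\Phi(\mathcal{A})$ under isomorphism is Borel.
\end{definition}

\begin{definition}
The class $\mathcal{C}$ is \textbf{faithfully Borel complete} if there is a faithful Borel reduction from $\Mod(L)$ to $\mathcal{C}$ for every countable language $L$.
\end{definition}

Function symbols can be replaced by their graphs, so it is enough to consider relational languages.
Our main result is the following.

\begin{theorem}\label{thm:main}
Let $L$ be a countable relational language.
There are a continuous map $\Phi:\Mod(L)\to\BA$, an invariant Borel set $\K\subseteq\BA$ and a Borel map $\Psi:\K\to\Mod(L)$ with these properties.
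\begin{enumerate}
\item $G\cong H$ if and only if $\Phi(G)\cong\Phi(H)$.
\item $\K$ is the closure of the range of $\Phi$ under isomorphism.
\item $\Phi(\Psi(\B))\cong\B$ for every $\B\in\K$.
\item If $L$ is computable, then $\Phi$ is computable.
\end{enumerate}
In particular, Boolean algebras are faithfully Borel complete.
\end{theorem}

\noindent The existence of a Borel map satisfying (1) is the theorem of Camerlo and Gao, which we do not use.
The new content is that the range is Borel up to isomorphism.
This has the following consequence, which locates Vaught's conjecture for Boolean algebras without deciding it.

\begin{corollary}\label{cor:vaught}
Vaught's conjecture holds for all $L_{\omega_1\omega}$ sentences if and only if it holds for those that extend the axioms of Boolean algebras.
\end{corollary}

The construction also gives results in Scott analysis.
Corollary~\ref{cor:gaps} shows that the theorem of Gonzalez and Harrison-Trainor has no analogue for Boolean algebras.
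Computable structures of Scott rank $\ock$ are known among trees \cite{CKM06} and among graphs, fields and linear orderings \cite{CGK07}.
We know of no earlier example among Boolean algebras.

\begin{theorem}\label{thm:rank}
There is a computable Boolean algebra of Scott rank $\ock$.
\end{theorem}

Our construction has parallels in the work of DeLapo and Gonzalez \cite{DG25} on index sets of countable spaces.
They build spaces from a sequence of modules together with an extra point at the limit of the sequence, and they pass from structures to spaces through interval topologies, recovering the coded information by Cantor--Bendixson analysis.
Both devices have analogues in this article.
Here there is one module for each embedding between finite structures, and the disjoint union of modules imitates the composition of embeddings.
The modules are recognized by counting copies of the ordinal spaces $\omega^n+1$ attached to Cantor sets.

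The algebra behind the modules also has precedents.
Realizing a monoid by Stone spaces is the subject of Ketonen's theorem, V-measures are due to Dobbertin \cite{Dob83}, and the free adjunction of refinements appears in work of Wehrung \cite{Weh98} and of Ara and Exel \cite{AE14}.
An embedding of a monoid is not sufficient for us, because we must also control the complement of every copy of one module inside another.
We obtain this control by giving each adjoined refinement a new, rationally independent weight.

There are three sections.
Section 2 constructs the modules and determines their clopen subsets.
Section 3 assembles them into the Stone space of a structure and proves the results stated above.

\section{Modules for Finite Embeddings}

The goal of this section is to assign a compact space $K_f$ to each embedding $f$ between finite structures.
The first subsection fixes terminology.
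The second constructs a monoid that records how the modules may be cut into pieces.
The third realizes this monoid topologically.

\subsection{Terminology and standard facts}

A \textbf{Stone space} is a compact metrizable zero-dimensional space.
We move freely between such a space and its countable algebra of clopen sets, and we write $\cong$ for both homeomorphism and isomorphism.
A point of $X$ has \textbf{rank} $k$ if it lies in the $k$th Cantor--Bendixson derivative of $X$ but not in the next.
It is a \textbf{condensation point} if all of its neighborhoods are uncountable.

We use three classical theorems.
\begin{itemize}
\item A nonempty countable compact metrizable space is determined up to homeomorphism by the largest rank of its points and the number of points of that rank \cite{MS20}.
\item The isomorphism class of a countable structure is Borel (Scott; see \cite[Section 16.C]{Kec95}).
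\item An invariant set is $\boldsymbol{\Pi}^0_\alpha$ if and only if it is defined by a $\Pi_\alpha$ sentence of $L_{\omega_1\omega}$ (L\'opez-Escobar and Vaught \cite{Vau74}).
\end{itemize}

Fix a countable relational language $L$ with symbols $R_0,R_1,\dots$.

\begin{definition}
A \textbf{diagram} of size $n$ is a structure $A$ with universe $n=\{0,\dots,n-1\}$ that interprets the symbols $R_i$ with $i<n$.
We write $|A|=n$.
When $|A|<|B|$, a \textbf{morphism} $f:A\to B$ is an injection that preserves and reflects the relations of $A$.
\end{definition}

The domain and codomain are part of the data of a morphism.
There are countably many diagrams and morphisms, and morphisms are closed under composition.
There is one diagram $\emptyset$ of size $0$, and it has one morphism to each other diagram.

\begin{definition}
A \textbf{weighted monoid} is a countable commutative monoid $M$ with a homomorphism $\nu:M\to[0,\infty)$, the \textbf{weight}, that vanishes only at $0$.
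Let $\Lambda(M)$ be the subgroup of $\mathbb{R}$ generated by $\nu(M)$.
An extension $M\subseteq M'$ of weighted monoids is \textbf{pure} if every element of $M'$ whose weight lies in $\Lambda(M)$ belongs to $M$.
\end{definition}

A pure extension of a pure extension is pure.
The union of a chain of pure extensions is a pure extension of each term.

A monoid has \textbf{refinement} if, whenever $a_1+a_2=b_1+b_2$, there are $z_{ij}$ with $a_i=z_{i1}+z_{i2}$ and $b_j=z_{1j}+z_{2j}$.
By induction, any two finite sums with the same value then have a common refinement.

\subsection{A monoid for composition}

Put $v_\emptyset=0$.
For nonempty diagrams $A$, choose reals $v_A\in(|A|,|A|+1)$ that are linearly independent over $\mathbb{Q}$.
Let $M_0$ be the commutative monoid generated by the morphisms, subject to
\[f+g=g\circ f \qquad (f:A\to B,\ g:B\to C).\]
Setting $\nu(f)=v_B-v_A$ for $f:A\to B$ makes $M_0$ a weighted monoid.

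\begin{lemma}\label{lem:paths}
Let $|A|<|B|$.
The elements of $M_0$ of weight $v_B-v_A$ are exactly the morphisms $A\to B$, and distinct morphisms $A\to B$ are distinct in $M_0$.
\end{lemma}

\begin{proof}
Consider a formal sum of morphisms with weight $v_B-v_A$, and view its terms as directed edges between diagrams.
At a nonempty diagram, linear independence shows that the indegree minus the outdegree is $1$ at $B$, is $-1$ at $A$, and is $0$ elsewhere.
The same holds at $\emptyset$, since these differences add up to zero.

Start at $A$ and follow edges.
Sizes increase along edges, so no diagram is visited twice, and the walk can be continued until it reaches $B$.
The unused edges have total weight zero, so there are none.
Thus the sum is a path from $A$ to $B$, and it equals the composite of that path in $M_0$.

The order of the edges on the path is determined by their sizes, so the composite is a function of the formal sum.
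Applying a defining relation, in either direction, preserves the weight and the composite.
Hence distinct morphisms are not identified.
\end{proof}

We next enlarge $M_0$.
One lemma covers both of the steps that we need.

\begin{lemma}\label{lem:adjoin}
Let $M$ be a weighted monoid, and let $\theta$ be a real outside the rational span of $\Lambda(M)$.
Let $P$ and $N$ be disjoint finite nonempty sets of new symbols, and let $s:P\times N\to M$ satisfy
\begin{equation}\label{eq:swap}
s(y,z)+s(y',z')=s(y,z')+s(y',z).
\end{equation}
Suppose that positive weights are assigned to the new symbols, with $\nu(P)\subseteq\theta+\Lambda(M)$, with $\nu(N)\subseteq-\theta+\Lambda(M)$, and with $\nu(y)+\nu(z)=\nu(s(y,z))$.

Let $M'$ be obtained by adjoining $P\cup N$ to $M$ subject to $y+z=s(y,z)$.
Then $M'$ is a pure extension of $M$.
Moreover, every element of $M'$ with weight in $\theta+\Lambda(M)$ lies in $P+M$, and every element with weight in $-\theta+\Lambda(M)$ lies in $N+M$.
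\end{lemma}

\begin{proof}
An element of $M'$ is represented by an expression consisting of an element of $M$ plus a finite formal sum of new symbols.
Two expressions represent the same element exactly when they are connected by moves that replace $y+z$ by $s(y,z)$, or the reverse.
The weights respect these moves, so $M'$ is weighted.

The \emph{excess} of an expression is its number of terms from $P$ minus its number of terms from $N$.
Moves preserve it.
An expression of excess $e$ has weight in $e\theta+\Lambda(M)$, and these cosets are pairwise distinct.

Given an expression of excess $0$, pair its terms from $P$ with its terms from $N$ and replace each pair using $s$.
The result is an element of $M$.
Any two pairings differ by a sequence of transpositions, so by \eqref{eq:swap} the result is independent of the pairing.
It is also unchanged by a move, because the two terms in the move may be paired with each other.
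Therefore $M$ embeds in $M'$, and its image is the set of elements of excess $0$.
This proves purity.
If the excess is $1$ or $-1$, pair all the new symbols but one to obtain the last assertion.
\end{proof}

\begin{proposition}\label{prop:monoid}
There is a weighted monoid $M\supseteq M_0$ with refinement such that the following hold.
\begin{enumerate}
\item For $|A|<|B|$, the elements of $M$ of weight $v_B-v_A$ are exactly the morphisms $A\to B$.
\item Every nonzero $a\in M$ is a sum $y_a+z_a$ in which each summand is the only element of $M$ with its weight.
\item $\Lambda(M)$ is freely generated by a set $\Theta$ of reals containing every $v_A$ with $A\neq\emptyset$.
\end{enumerate}
\end{proposition}

\begin{proof}
We build a chain of pure extensions $M_0\subseteq M_1\subseteq\cdots$.
Each step applies Lemma~\ref{lem:adjoin} in one of two ways, with a real $\theta$ outside the rational span of $\Lambda(M_i)$.
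This span is countable, so $\theta$ can be found in any nonempty open interval.

\emph{Splitting.}
Let $a\in M_i$ be nonzero.
Take $P=\{y\}$, $N=\{z\}$ and $s(y,z)=a$.
Choose $\theta\in(0,\nu(a))$, and put $\nu(y)=\theta$ and $\nu(z)=\nu(a)-\theta$.
An element of $M_{i+1}$ of weight $\theta$ has the form $y+x$ with $\nu(x)=0$, so it equals $y$.
In the same way, $z$ is the only element with its weight.
Both statements remain true in every pure extension of $M_{i+1}$.

\emph{Refining.}
Let $a_1+a_2=b_1+b_2$ in $M_i$, with all four terms nonzero.
Take $P=\{z_{11},z_{22}\}$ and $N=\{z_{12},z_{21}\}$, and put
\[s(z_{11},z_{12})=a_1,\quad s(z_{22},z_{21})=a_2,\quad s(z_{11},z_{21})=b_1,\quad s(z_{22},z_{12})=b_2.\]
The only nontrivial instance of \eqref{eq:swap} is the given equation.
Choose $\theta$ with
\[\max\{0,\nu(b_1)-\nu(a_2)\}<\theta<\min\{\nu(a_1),\nu(b_1)\}.\]
This interval is nonempty because all four terms have positive weight.
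Give $z_{11},z_{12},z_{21},z_{22}$ the respective weights
\[\theta,\qquad \nu(a_1)-\theta,\qquad \nu(b_1)-\theta,\qquad \nu(a_2)-\nu(b_1)+\theta.\]
They meet the hypotheses of the lemma, and the $z_{ij}$ refine the equation.

Schedule the steps so that every nonzero element is eventually split and every equation with four nonzero terms is eventually refined.
Let $M$ be the union.
An equation with a zero term already has a refinement, so $M$ has refinement.
Item (1) follows from purity and Lemma~\ref{lem:paths}, and item (2) follows from the splitting steps.
Finally, $\Lambda(M_0)$ is freely generated by the nonzero $v_A$, and each step adds one free generator $\theta$.
This gives (3).
\end{proof}

Fix $M$ and $\Theta$ for the rest of the article.
For $n\geq1$, define a homomorphism $c_n:\Lambda(M)\to\mathbb{Z}$ by putting $c_n(\theta)=\lfloor n\theta\rfloor$ for $\theta\in\Theta$.
Each $\lambda\in\Lambda(M)$ is a fixed integer combination of elements of $\Theta$, so
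\begin{equation}\label{eq:density}
\lim_{n\to\infty}c_n(\lambda)/n=\lambda.
\end{equation}
For a morphism $f:A\to B$, we have $c_n(\nu(f))=\lfloor nv_B\rfloor-\lfloor nv_A\rfloor\geq0$ for every $n$.

\begin{definition}
A \textbf{V-measure} on a Stone space $Y$ is a finitely additive map $\mu$ from its clopen sets to $M$ such that
\begin{itemize}
\item $\mu(V)=0$ only if $V=\emptyset$, and
\item whenever $\mu(V)=b+c$, there is a clopen partition $V=V_1\sqcup V_2$ with $\mu(V_1)=b$ and $\mu(V_2)=c$.
\end{itemize}
\end{definition}

The next lemma is due to Dobbertin \cite{Dob83}.
We include its proof in order to refer to the construction later.

\begin{lemma}\label{lem:V}
For every nonzero $a\in M$, there is a Stone space $Y$ with a V-measure such that $\mu(Y)=a$.
It is unique up to a measure-preserving homeomorphism.
Clopen subspaces and finite disjoint unions of V-measured spaces are V-measured.
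\end{lemma}

\begin{proof}
Build a finitely branching tree, level by level, whose nodes have nonzero labels in $M$.
The root has label $a$, and the label of each node is the sum of the labels of its children.
A \emph{request} consists of a set of nodes on one level and an expression of the sum of their labels as $b+c$.
To meet it, consider the descendants of those nodes on the current level.
Use refinement to split each of their labels into two parts, so that the first parts add up to $b$ and the second parts to $c$.
The nonzero parts label their children, and every other current node receives one child.
Meet every request at some stage, and let $Y$ be the space of paths.
The labels define a V-measure on $Y$.

For uniqueness, suppose that clopen partitions of two such spaces are matched so that corresponding cells have equal measure.
Any further clopen set on either side splits the cells on that side.
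The V-measure property gives matching splittings on the other side, and empty pieces correspond to empty pieces.
A back-and-forth construction now gives a measure-preserving isomorphism of the clopen algebras.

The assertion about subspaces is immediate.
The assertion about disjoint unions follows by refining an equation $\mu(V)+\mu(V')=b+c$.
\end{proof}

\subsection{Ordinal marks and the modules}

We now make the measure visible in the topology.
For $n\geq1$, give $\omega^n+1$ its interval topology.
Let $T_n$ be obtained by identifying its top point with one point of a disjoint Cantor set.
We call the identified point the \textbf{junction} of $T_n$.

The classification of countable compact spaces and the homogeneity of the Cantor set give two facts.
\begin{itemize}
\item[(T1)] A clopen subset of $T_n$ that contains the junction is homeomorphic to $T_n$.
\item[(T2)] A clopen subset $W$ of $T_n$ that omits the junction is the disjoint union of a Cantor set and a countable compact space with all ranks below $n$, either of which may be absent.
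Consequently $W\sqcup T_m\cong T_m$ for all $m\geq n$.
\end{itemize}

\begin{definition}
An \textbf{$n$-mark} of a space is a condensation point that lies in the closure of the points of rank $n-1$, but not in the closure of the points of rank $n$.
Write $m_n(U)$ for the number of $n$-marks of $U$.
The \textbf{density} of $U$ is $\delta(U)=\lim_n m_n(U)/n$, when this limit exists.
\end{definition}

Being an $n$-mark is a local property.
The junction of $T_n$ is an $n$-mark, and $T_n$ has no other marks of any kind.

\begin{definition}
Suppose that $Y$ is a nonempty Stone space with a V-measure $\mu$, that $D=\bigsqcup_{n\geq1}D_n$ with each $D_n$ finite, and that $\ell:D\to Y$ is a map.
Suppose also that, for each clopen $V\subseteq Y$,
\begin{equation}\label{eq:count}
|D_n\cap\ell^{-1}(V)|=c_n(\nu(\mu(V)))\quad\text{for all but finitely many }n.
\end{equation}
For $d\in D_n$, let $T_d$ be a copy of $T_n$.
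The associated \textbf{decorated space} has underlying set $Y\sqcup\bigsqcup_{d\in D}T_d$.
Its topology is generated by the open subsets of the $T_d$ and by the sets obtained by removing finitely many $T_d$ from a set
\[V^*=V\cup\bigcup_{\ell(d)\in V}T_d \qquad (V\subseteq Y\text{ clopen}).\]
\end{definition}

A decorated space is Hausdorff and has a countable base of clopen sets.
It is compact because any open set containing $Y$ contains all but finitely many $T_d$.
So it is a Stone space.
Changing finitely many values of $\ell$ affects neither the topology nor \eqref{eq:count}.
A disjoint union of two decorated spaces is decorated, by Lemma~\ref{lem:V}.

If $U$ is clopen and $V=U\cap Y$, then $U\mathbin{\triangle}V^*$ is compact and misses $Y$.
Thus $U$ differs from $V^*$ only inside finitely many $T_d$.
We put $\mu(U)=\mu(V)$.
This is finitely additive in $U$.

\begin{lemma}\label{lem:invariant}
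If $U$ is a clopen subset of a decorated space, then each $m_n(U)$ is finite and $\delta(U)=\nu(\mu(U))$.
Homeomorphic clopen subsets of decorated spaces have the same value of $\mu$.
\end{lemma}

\begin{proof}
By \eqref{eq:density} and \eqref{eq:count}, every neighborhood of a point of $Y$ contains whole copies of $T_n$ for all large $n$.
Such a point is a limit of points of every finite rank, so it is not a mark.
The $n$-marks are therefore exactly the junctions of the $T_d$ with $d\in D_n$.
It follows that $m_n(U)$ is finite and equals $c_n(\nu(\mu(U)))$ for all large $n$.
Equation \eqref{eq:density} now gives the density.

In particular, $\mu(U)=0$ if and only if $\delta(U)=0$.
Let $a\neq0$, and take $y_a,z_a$ from Proposition~\ref{prop:monoid}(2).
We show that $\mu(U)=a$ if and only if $U$ has a partition into two clopen sets of densities $\nu(y_a)$ and $\nu(z_a)$.
If $\mu(U)=a$, split $U\cap Y$ into sets $V_1,V_2$ of measures $y_a,z_a$, and use $U\cap V_1^*$ and its complement in $U$.
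Conversely, clopen sets with these densities must have measures $y_a$ and $z_a$, because no other elements have these weights.
The condition refers only to the topology of $U$, so the lemma follows.
\end{proof}

The numbers of marks and the measure are complete invariants, apart from sets of measure zero.

\begin{lemma}\label{lem:recognize}
Let $U$ and $U'$ be clopen subsets of decorated spaces.
If $\mu(U)=\mu(U')\neq0$ and $m_n(U)=m_n(U')$ for every $n$, then $U\cong U'$.
\end{lemma}

\begin{proof}
We first reduce to the case of whole decorated spaces.
Only finitely many $T_d$ are cut by $U$.
The pieces that contain their junctions are full copies of the corresponding $T_n$, by (T1).
Since $U$ meets $Y$, it contains whole copies of $T_m$ for arbitrarily large $m$, and one of these absorbs the other pieces by (T2).
After changing finitely many values of $\ell$, we see that $U$ is homeomorphic to a decorated space over $U\cap Y$.
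The same applies to $U'$.

By Lemma~\ref{lem:V}, we may now assume that the two spaces are built over the same $(Y,\mu)$, from data $(D,\ell)$ and $(D',\ell')$ with $|D_n|=|D'_n|$ for every $n$.
Fix successively finer clopen partitions $\PP_0=\{Y\},\PP_1,\dots$ that generate the clopen algebra of $Y$.
Let $k(n)$ be the largest $k\leq n$ such that
\[|D_n\cap\ell^{-1}(V)|=|D'_n\cap(\ell')^{-1}(V)|\quad\text{for all }V\in\PP_k.\]
The value $k=0$ always qualifies, and $k(n)\to\infty$ by \eqref{eq:count}.

Choose a bijection $d\mapsto d'$ from $D_n$ to $D'_n$ such that $\ell(d)$ and $\ell'(d')$ lie in the same cell of $\PP_{k(n)}$.
Fix a clopen $V\subseteq Y$.
Since each $D_n$ is finite and $k(n)\to\infty$, all but finitely many $d$ satisfy
\[\ell(d)\in V\iff\ell'(d')\in V.\]
Hence the map that fixes $Y$ and sends each $T_d$ homeomorphically onto $T_{d'}$ is a homeomorphism.
\end{proof}

\begin{proposition}\label{prop:modules}
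For each morphism $f$, there is a decorated space $K_f$ with $\mu(K_f)=f$ and $m_n(K_f)=c_n(\nu(f))$ for every $n$.
Whenever $g\circ f$ is defined,
\[K_f\sqcup K_g\cong K_{g\circ f}.\]
\end{proposition}

\begin{proof}
Take the space $Y$ of total measure $f$ constructed in Lemma~\ref{lem:V}, and let $\PP_k$ be the partition given by level $k$ of its tree.
Let $k(n)$ be the largest $k\leq n$ such that $c_n(\nu(\mu(V)))\geq0$ for all $V\in\PP_k$.
The value $k=0$ qualifies because $c_n(\nu(f))\geq0$, and $k(n)\to\infty$ by \eqref{eq:density}.
For each $V\in\PP_{k(n)}$, put $c_n(\nu(\mu(V)))$ elements into $D_n$, and let $\ell$ send them to the leftmost path in $V$.
Additivity of $c_n$ gives \eqref{eq:count}, and also gives $|D_n|=c_n(\nu(f))$ for every $n$.
This defines $K_f$.

The spaces $K_f\sqcup K_g$ and $K_{g\circ f}$ have the same measure and the same numbers of marks.
Lemma~\ref{lem:recognize} applies.
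\end{proof}

Write $K_A$ for the module of the morphism $\emptyset\to A$, and let $K_\emptyset$ be empty.
For every $f:A\to B$, we have $K_A\sqcup K_f\cong K_B$.
On the other hand, distinct morphisms $A\to B$ have non-homeomorphic modules by Lemma~\ref{lem:invariant}.
Thus the complement of a copy of $K_A$ in $K_B$ can remember a particular embedding of $A$ into $B$.

\section{Countable Structures as Stone Spaces}

A countably infinite structure is the limit of a sequence of finite embeddings.
We take the modules of those embeddings and add one point at their limit.
We first show that the resulting space determines the structure and is determined by it.
We then axiomatize the spaces that arise, and finish with the applications.

Let $G\in\Mod(L)$.
A \textbf{tuple} in $G$ will mean an injection $\bar a:n\to\omega$.
Pulling back the relations $R_i$ with $i<n$ gives the diagram of $\bar a$.
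If the range of $\bar a$ is properly contained in the range of $\bar b$, there is a unique morphism $f(\bar a,\bar b)$ between their diagrams such that $\bar a=\bar b\circ f(\bar a,\bar b)$.

Choose tuples $\bar a=\bar a_0,\bar a_1,\dots$ whose ranges strictly increase and cover $\omega$.
Define the locally compact space
\[Z(G,\bar a)=\bigsqcup_{i\in\omega}K_{f(\bar a_i,\bar a_{i+1})}.\]

\begin{lemma}\label{lem:tails}
Up to homeomorphism, $Z(G,\bar a)$ depends only on the isomorphism type of $(G,\bar a)$.
\end{lemma}

\begin{proof}
Passing to a subsequence that retains $\bar a_0$ groups the modules into finite blocks.
By Proposition~\ref{prop:modules}, this does not change the homeomorphism type.
Given two sequences starting at $\bar a$, form a third that starts at $\bar a$ and then takes sufficiently late terms from the two in alternation.
It has a subsequence in common with each, so all three give homeomorphic spaces.
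Finally, an isomorphism of structures carries a sequence of tuples to one with exactly the same morphisms.
\end{proof}

Let $G_j$ be the diagram of the tuple $(0,\dots,j-1)$, and let $\iota_j:G_j\to G_{j+1}$ be the inclusion.

\begin{definition}
Put $Z_G=\bigsqcup_jK_{\iota_j}$.
Let $X_G=Z_G\cup\{\infty\}$ be its one-point compactification, and let $\Phi(G)$ be the clopen algebra of $X_G$.
\end{definition}

The space $Z_G$ is a copy of $Z(G,\bar a)$ for the empty tuple $\bar a$.
Let $U_j=\bigsqcup_{i<j}K_{\iota_i}$, so that $U_j\cong K_{G_j}$.
Every compact open subset of $Z_G$ lies in some $U_j$, and the results of Section 2 apply to it.
Since $m_1(U_j)=\lfloor v_{G_j}\rfloor=j$, the point $\infty$ is the only point of $X_G$ all of whose neighborhoods contain infinitely many $1$-marks.
Every homeomorphism $X_G\to X_H$ therefore restricts to a homeomorphism $Z_G\to Z_H$.

Call a compact open set $U\subseteq Z_G$ \textbf{good of type $A$} if $\delta(U)=v_A$.
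Suppose that $U\subseteq U'$ are good of types $A$ and $B$, with $|A|<|B|$.
Then $\mu(U'\setminus U)$ has weight $v_B-v_A$, so it is a morphism $A\to B$ by Proposition~\ref{prop:monoid}(1).

In particular, for all large $j$ the element $\mu(U_j\setminus U)$ is a morphism $A\to G_j$.
Regard it as a map $|A|\to\omega$ and call it $t(U)$.
It is a tuple with diagram $A$.
It does not depend on $j$, because $\mu(U_{j+1}\setminus U_j)=\iota_j$.
For $U\subseteq U'$ as above, additivity of $\mu$ and Lemma~\ref{lem:paths} give
\begin{equation}\label{eq:functor}
t(U)=t(U')\circ\mu(U'\setminus U).
\end{equation}
Note that $t(U_j)=(0,\dots,j-1)$.

\begin{proposition}\label{prop:read}
For every homeomorphism $h:Z_G\to Z_H$, there is an isomorphism $e:G\to H$ such that $e\circ t(U)=t(h(U))$ for every good $U$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:invariant}, $h$ preserves density and measure.
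Thus $h(U_j)$ is good of type $G_j$, and $\mu(h(U_{j+1})\setminus h(U_j))=\iota_j$.
By \eqref{eq:functor}, the tuples $t(h(U_j))$ extend one another.
The $j$th of them has diagram $G_j$, so their union is an embedding $e:G\to H$.

Let $U$ be good and take $j$ large.
Applying \eqref{eq:functor} on both sides gives
\[t(h(U))=t(h(U_j))\circ\mu(U_j\setminus U)=e\circ t(U).\]
Every good subset of $Z_H$ has the form $h(U)$, and the tuples of good sets cover $H$.
Hence $e$ is onto.
\end{proof}

The next lemma is the control over complements that makes the reduction faithful.
Call a compact open set \textbf{standard of type $A$} if it is homeomorphic to $K_A$.
Such a set is good of type $A$.

\begin{lemma}\label{lem:complement}
Let $U\subseteq Z_G$ be standard of type $A$.
If $U\subseteq U_j$ and $j>|A|$, then $U_j\setminus U\cong K_f$ for the morphism $f=\mu(U_j\setminus U)$.
Consequently $Z_G\setminus U\cong Z(G,t(U))$.
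Moreover, every tuple in $G$ is $t(U)$ for some standard $U$.
\end{lemma}

\begin{proof}
For every $n$,
\[m_n(U_j\setminus U)=m_n(K_{G_j})-m_n(K_A)=c_n(v_{G_j}-v_A)=m_n(K_f).\]
Lemma~\ref{lem:recognize} gives $U_j\setminus U\cong K_f$.
Adding the modules $K_{\iota_i}$ for $i\geq j$ gives a copy of $Z(G,t(U))$.

Now let $\bar a$ be a tuple with diagram $A$.
For large $j$, it defines a morphism $f:A\to G_j$.
Since $U_j\cong K_A\sqcup K_f$, there is a standard $U\subseteq U_j$ of type $A$ with $U_j\setminus U\cong K_f$.
Lemma~\ref{lem:invariant} gives $\mu(U_j\setminus U)=f$, so $t(U)=\bar a$.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $G\cong H$, then $X_G\cong X_H$ by Lemma~\ref{lem:tails}.
The converse follows from Proposition~\ref{prop:read}.
This proves (1).

Let $\B\in\BA$ and $b\in\B$.
Say that $b$ has \emph{shape} $K$ if the relative algebra of $\B$ below $b$ is isomorphic to the clopen algebra of $K$.
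Say that $b$ is \emph{bounded} if its shape is a clopen subset of some $K_A$.
Let $\K$ consist of the algebras satisfying the following conditions.
\begin{itemize}
\item[(I)] The bounded elements form a maximal ideal.
\item[(II)] If $u$ has shape $K_A$ and $b$ is bounded, then there are a morphism $f$ with domain $A$ and an element $w$ of shape $K_f$ such that $u\wedge w=0$ and $b\leq u\vee w$.
\end{itemize}
Only countably many shapes occur in these conditions.
Having a given shape is Borel by Scott's theorem, and all the quantifiers range over countable sets.
Thus $\K$ is Borel, and it is clearly invariant.

\setcounter{claim}{0}
\renewcommand{\theclaim}{\ref{thm:main}.\arabic{claim}}

\begin{claim}
Every $\Phi(G)$ belongs to $\K$.
\end{claim}

\begin{proof}
A clopen subset of $X_G$ that omits $\infty$ lies in some $U_j\cong K_{G_j}$, so it is bounded.
One that contains $\infty$ has infinitely many $1$-marks, so it is not bounded.
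This proves (I).
For (II), take $j>|A|$ such that $u\cup b\subseteq U_j$, and let $w=U_j\setminus u$.
It has the required shape by Lemma~\ref{lem:complement}.
\end{proof}

\begin{claim}
There is a Borel map $\Psi:\K\to\Mod(L)$ such that $\Phi(\Psi(\B))\cong\B$.
\end{claim}

\begin{proof}
Given $\B\in\K$, list its bounded elements $b_0,b_1,\dots$ in their order as natural numbers.
Put $u_0=0$ and $A_0=\emptyset$.
Suppose that $u_i$ has shape $K_{A_i}$.
Apply (II) to $u_i$ and $b_i$, taking the first witnesses $f_i:A_i\to A_{i+1}$ and $w_i$ in a fixed enumeration.
Put $u_{i+1}=u_i\vee w_i$.
It has shape $K_{A_{i+1}}$ by Proposition~\ref{prop:modules}.

The sizes of the $A_i$ tend to infinity, so the direct limit of the $f_i$ is a countably infinite $L$-structure.
Number its elements in order of appearance, and call the result $\Psi(\B)$.
All the choices were Borel in $\B$.

The $u_i$ are bounded, and they generate the ideal in (I).
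In the Stone space of $\B$, their union is therefore the complement of one point.
This union is the disjoint union of the $w_i$, so it is homeomorphic to $\bigsqcup_iK_{f_i}$.
By Lemma~\ref{lem:tails}, it is homeomorphic to $Z_{\Psi(\B)}$.
Passing to one-point compactifications proves the claim.
\end{proof}

These two claims give (2) and (3).
It remains to present $\Phi(G)$ on $\omega$.

\begin{claim}\label{claim:effective}
The construction can be carried out so that $\Phi$ is computable from the arity function of $L$.
\end{claim}

\begin{proof}
Work relative to that function.
Choose each member of $\Theta$ in the form $q\sqrt{p}$, with $q$ a positive rational and $p$ a previously unused prime.
These numbers are irrational and rationally independent, and a suitable one can be found effectively in each required interval.
The weight of a word in the generators of $M$ is then a computable integer combination of members of $\Theta$.
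So we can decide whether the word is zero, and we can compute each $c_n$ of its weight.

The equations that follow from the relations at any stage of Proposition~\ref{prop:monoid} can be enumerated.
We may therefore schedule the splitting and refining steps effectively, and equality in $M$ is computably enumerable.
The requests in Lemma~\ref{lem:V} can then be enumerated too, and the required refinements can be found by search.
Hence the trees, the sets $D_n$ and the paths $\ell(d)$ in Proposition~\ref{prop:modules} are computable uniformly in $f$.

The clopen algebras of the $T_n$ are uniformly computable.
A clopen subset of $K_f$ has a unique description as a set $V^*$ with finitely many modifications inside the $T_d$.
This gives uniformly computable presentations of the clopen algebras of the $K_f$, each with universe $\omega$.
Finally, a clopen subset of $X_G$ is a finite union of clopen subsets of modules, or the complement of such a union.
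These descriptions give a presentation of $\Phi(G)$ on $\omega$ that is uniformly computable from $G$.
\end{proof}

The claim proves (4), and it shows that $\Phi$ is continuous for every $L$.
If $\mathcal{A}\subseteq\Mod(L)$ is invariant, then (1)--(3) show that the closure of $\Phi(\mathcal{A})$ under isomorphism is $\Psi^{-1}(\mathcal{A})$.
This is Borel whenever $\mathcal{A}$ is, so $\Phi$ is faithful.
\end{proof}

Vaught's conjecture for a sentence asserts that its models with universe $\omega$ either fall into countably many isomorphism classes or include a perfect set of pairwise non-isomorphic structures.

\begin{proof}[Proof of Corollary~\ref{cor:vaught}]
Let $\varphi$ be an $L_{\omega_1\omega}$ sentence.
We may assume that its language is countable and relational.
The set $\Psi^{-1}(\Mod(\varphi))$ is invariant and Borel, so it is the class of models of a sentence $\varphi^*$ extending the axioms of Boolean algebras.
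The maps $\Phi$ and $\Psi$ induce mutually inverse bijections between the isomorphism types of models of $\varphi$ and of $\varphi^*$.
The two sentences thus have the same number of countably infinite models.

Each map is injective on a set of pairwise non-isomorphic models.
The image of a perfect such set is therefore uncountable and Borel, so it contains a perfect set.
Hence $\varphi$ is a counterexample to Vaught's conjecture if and only if $\varphi^*$ is.
\end{proof}

The sentence $\varphi^*$ is more complicated than $\varphi$ by only a fixed amount.
This gives the promised gaps in Scott spectra.

\begin{corollary}\label{cor:gaps}
There is a countable ordinal $\gamma$ such that, for every countable $\alpha$, some satisfiable $\Pi_\gamma$ sentence of Boolean algebras has no countable model with a $\Pi_\alpha$ Scott sentence.
\end{corollary}

\begin{proof}
Harrison-Trainor \cite{HT18} proved that, for each countable $\alpha$, there is a satisfiable $\Pi_2$ sentence in a countable language with no countable model that has a $\Pi_\alpha$ Scott sentence.
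Let $L$ have infinitely many relation symbols of each arity.
Replacing functions by graphs and declaring unused symbols empty identifies the structures in any countable language with an invariant $\boldsymbol{\Pi}^0_2$ subspace of $\Mod(L)$.
So, for each $\alpha$, there is a nonempty invariant $\boldsymbol{\Pi}^0_2$ set $\mathcal{A}_\alpha\subseteq\Mod(L)$ that contains no $\boldsymbol{\Pi}^0_\alpha$ isomorphism class.

Since $\K$ and $\Psi$ are Borel, there is one countable $\gamma$ such that the preimage under $\Psi$ of every $\boldsymbol{\Pi}^0_2$ set is $\boldsymbol{\Pi}^0_\gamma$.
Thus $\Psi^{-1}(\mathcal{A}_\alpha)$ is defined by a satisfiable $\Pi_\gamma$ sentence, which we may take to exclude finite algebras.
If a model $\B$ had a $\Pi_\alpha$ Scott sentence, its isomorphism class would be $\boldsymbol{\Pi}^0_\alpha$.
The preimage of that class under the continuous map $\Phi$ is the isomorphism class of $\Psi(\B)\in\mathcal{A}_\alpha$, which is a contradiction.
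\end{proof}

We end with Theorem~\ref{thm:rank}, using the conventions for Scott rank in \cite{CKM06,CGK07}.
A computable structure has Scott rank $\ock$ exactly when each automorphism orbit of finite sequences is hyperarithmetical, but the relation of lying in the same orbit is not.
There is a computable graph $G$ of this rank \cite{CGK07}.

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Let $G$ be such a graph, and let $\B=\Phi(G)$ have the computable presentation from Claim~\ref{claim:effective}.
From the code of a clopen set $U\subseteq X_G$, we can decide whether $\infty\in U$.
If $\infty\notin U$, we can compute a word for $\mu(U)$ and each of the numbers $m_n(U)$.

We first check that homeomorphism between compact open subsets of $Z_G$ is an arithmetical relation on codes.
For sets of nonzero measure, this follows from Lemmas~\ref{lem:invariant} and~\ref{lem:recognize}.
By (T1) and (T2), a set of measure zero is a finite disjoint union of copies of spaces $T_n$, possibly a Cantor set, and a countable compact space with finite ranks.
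The Cantor set is absorbed if any $T_n$ is present, and the countable part is absorbed if some $T_n$ is present with $n$ above all of its ranks.
The homeomorphism type is therefore determined by the numbers $m_n$, the number of points of each finite rank, and whether the set is countable.
All of these can be read from its code.
The standard sets and the map $U\mapsto t(U)$ are likewise arithmetical.

Let $W_1,\dots,W_r$ be a clopen partition of a standard set $U$.
A sequence $(W'_1,\dots,W'_r)$ lies in its orbit under $\operatorname{Aut}(\B)$ if and only if both of the following hold.
\begin{enumerate}
\item[(a)] The $W'_i$ are disjoint compact open subsets of $Z_G$, and $W'_i\cong W_i$ for each $i$.
\item[(b)] For $U'=\bigcup_iW'_i$, the tuples $t(U)$ and $t(U')$ lie in the same orbit of $G$.
\end{enumerate}
Necessity follows from Proposition~\ref{prop:read}.
For sufficiency, (a) shows that $U'$ is standard.
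Condition (b) and Lemmas~\ref{lem:tails} and~\ref{lem:complement} then give $Z_G\setminus U\cong Z_G\setminus U'$.
Combine this homeomorphism with those in (a), and extend the result to $\infty$.

The orbit of $t(U)$ in $G$ is hyperarithmetical, so the orbit of $(W_1,\dots,W_r)$ is too.
Every finite sequence from $\B$ is obtained by applying Boolean terms to a clopen partition of some $U_j$.
Its orbit is the image of the orbit of that partition under those terms.
Hence every orbit of $\B$ is hyperarithmetical.

Finally, take $r=1$ in the criterion above and use the last assertion of Lemma~\ref{lem:complement}.
Two tuples $\bar a,\bar b$ lie in the same orbit of $G$ if and only if there are standard sets $U,U'$ in the same orbit of $\B$ with $t(U)=\bar a$ and $t(U')=\bar b$.
If the orbit relation of $\B$ were hyperarithmetical, the orbit relation of $G$ would be as well.
It is not, so $\B$ has Scott rank $\ock$.
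\end{proof}

\end{document}
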